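\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Acrys}{A_{\mathrm{crys}}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title[Stable splitting of uniform groups]{Stable splitting of uniform groups and flat bundles of prime power level}
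\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a uniform pro-$p$ group. We show that the classifying space of its subgroup $G^p$ is stably a wedge of spheres and Moore spectra. This extends the Lazard isomorphism for $G^p$ to generalized cohomology theories. By the same method, we show that one prime is enough in the theorem of Deligne and Sullivan: a flat complex vector bundle on a finite complex is topologically trivial if its monodromy is trivial modulo $p^3$ for an odd prime $p$, or modulo $16$. There is no restriction on the rank or the dimension.

Both results come from comparing the Eilenberg--Moore filtration of $BG^p$ with the vanishing line in the Adams spectral sequence.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A pro-$p$ group $G$ is \emph{uniform} if it is finitely generated and torsion-free, and $[G,G]\subseteq G^p$ (for $p=2$, $[G,G]\subseteq G^4$). Every compact $p$-adic Lie group has an open subgroup of this kind. A uniform group $G$ has a Lie algebra $\fg$ over $\Z_p$, and its Frattini subgroup $G^p$ is uniform with Lie algebra $p\fg$ \cite{DDMS}. The continuous cohomology of $G$ was determined by Lazard and, integrally, by Huber, Kings and Naumann:

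\begin{thm}[{\cite[V.2.2.6.3, V.2.2.7.2]{Laz}, \cite[Theorem 3.3.3]{HKN}}]\label{thm:lazard}
If $G$ is uniform, then $H^*(G;\F_p)$ is the exterior algebra on $H^1(G;\F_p)$, and $H^*(G;\Z_p)\cong H^*(\fg;\Z_p)$.
\end{thm}

Lazard's duality theorem for such groups has been lifted to the sphere spectrum by Clausen \cite{Cla}. To do the same for Theorem \ref{thm:lazard}, one has to identify the $p$-complete spectrum
\[
\Sigma^\infty BG:=\lim_U\Sigma^\infty B(G/U),
\]
where $U$ runs over the open normal subgroups. Theorem \ref{thm:lazard} gives its cellular chain complex. Once $\dim G\geq 2p-1$, however, there is room for attaching maps in positive stems. We show that none of them remain after a single step down the Frattini series.

\begin{thm}\label{thm:split}
Let $G$ be a uniform pro-$p$ group. Then $\Sigma^\infty BG^p$ is a finite wedge of $p$-complete spheres and Moore spectra:
\[
\Sigma^\infty BG^p\simeq\bigvee_{j\geq1}\Sigma^jM\big(H_j(p\fg;\Z_p)\big)^\wedge_p .
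\]
\end{thm}

For odd $p$, this applies for instance to the congruence subgroups of level $p^n$ in $\GL_d(\Z_p)$ and in the Morava stabilizer groups, for every $n\geq2$.

The argument is unstable in nature, and it also applies to flat bundles. Here the basic result is the following.

\begin{thm}[Deligne--Sullivan \cite{DS}]\label{thm:DS}
Let $X$ be a connected finite complex, $A\subset\C$ a finitely generated subring, and $\rho\colon\pi_1X\to\GL_d(A)$ a representation. If $\rho$ is trivial modulo two maximal ideals of distinct residue characteristics, then the associated complex vector bundle is trivial.
\end{thm}

In their proof, a congruence at $p$ trivializes the bundle after completion at every prime except $p$, and the second ideal takes care of $p$. The recent version for canonical extensions in \cite[\S13]{IS} likewise uses two primes. This leaves open the case of prime power level; see \cite{Arl} for related work on the cohomology of congruence subgroups. One maximal ideal is certainly not enough, as the flat line bundles on lens spaces show. We prove that a fixed power of one prime is.

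\begin{thm}\label{thm:flat}
Let $X$ be a connected finite complex, $A\subset\C$ a subring in which $p$ is not invertible, and $\rho\colon\pi_1X\to\GL_d(A)$ a representation. Suppose that $\rho$ is trivial modulo $p^3A$ if $p$ is odd, or modulo $16A$ if $p=2$. Then the associated complex vector bundle is trivial.
\end{thm}

After embedding $A$ in the ring of integers of a finite extension $L$ of $\Q_p$, this becomes a statement about the groups $\Gamma_n=1+p^nM_d(\cO_L)$. \'Etale homotopy theory extends the classifying map of the flat bundle to a map $\xi\colon B\Gamma_1\to BU(d)^\wedge_p$ on the profinite classifying space, and we must show that $\xi$ is null on $B\Gamma_3$ (on $B\Gamma_4$ if $p=2$). Using syntomic cohomology, we show in Proposition \ref{prop:order} that $p^{2i-1}c_i(\xi)=0$. It then suffices to apply the two parts of the next result in turn.

\begin{prop}\label{prop:restrict}
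Let $G$ be a uniform pro-$p$ group.
\begin{enumerate}
\item A class in $H^k(G;\Z_p)$ which is killed by $p^{k-1}$ restricts to zero on $G^p$.
\item A map $BG\to BU(d)^\wedge_p$ whose Chern classes vanish in $H^*(G;\Z_p)$ is nullhomotopic on $BG^p$.
\end{enumerate}
\end{prop}

The content of (2) is that a bundle with zero Chern classes still faces obstructions in all the homotopy groups of $U(d)$, up to the dimension of $G$, and these all disappear at once.

Theorem \ref{thm:split} and Proposition \ref{prop:restrict} rest on one observation. In the Eilenberg--Moore spectral sequence of $BG^p\to BG\to B(G/G^p)$, the group $H^k(G^p;\F_p)$ lies entirely in $\Tor_k$. We show in Section \ref{sec:EM} that an obstruction carried by the $k$-cells of $BG^p$ therefore has Adams filtration at least $k$. This places it above the Adams vanishing line.

The construction uses Rector's cosimplicial form of the Eilenberg--Moore spectral sequence \cite{Rec}, and is an elementary unstable analogue of a synthetic spectrum in the sense of Pstr\k{a}gowski \cite{Pst}. The strategy of choosing a synthetic lift for which the obstruction groups vanish is due to Burklund \cite{Bur}; see also \cite{BHS} for the use of vanishing lines in this way.

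We record two consequences. The first is the promised form of the Lazard isomorphism. It covers $p$-adic $K$-theory, complex cobordism, and the Morava $K$- and $E$-theories.

\begin{cor}
Let $G$ be uniform and let $E$ be a $p$-complete spectrum. Then the Atiyah--Hirzebruch spectral sequence for $E^*(BG^p)$ collapses at $E_2$. If $\pi_*E$ is concentrated in even degrees, then there are additive isomorphisms
\[
E^n(BG^p)\cong\bigoplus_kH^k(p\fg;\pi_{k-n}E).
\]
\end{cor}

\begin{proof}
For each summand in Theorem \ref{thm:split}, the spectral sequence lives in at most two adjacent columns. If $\pi_*E$ is even, these contribute to degrees of opposite parity.
\end{proof}

\begin{cor}
Suppose that $N>1$ is not a prime, the square of a prime, or $8$. Then for every $d$, the standard flat $\C^d$-bundle on the classifying space of $\ker(\GL_d(\Z)\to\GL_d(\Z/N))$ is trivial. Likewise, the Gauss--Manin bundle $H^1_{\mathrm{dR}}$ of an abelian scheme with full level $N$ structure over a complex variety is topologically trivial.
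\end{cor}

\begin{proof}
In both cases the base has the homotopy type of a finite complex, and the monodromy is integral and trivial modulo $N$. Apply Theorem \ref{thm:flat} if $N$ is a prime power, and Theorem \ref{thm:DS} otherwise.
\end{proof}

\begin{rmk}
We do not know whether $\Sigma^\infty BG$ itself splits for every uniform $G$, and we do not claim that the levels $p^3$ and $16$ are the smallest possible.
\end{rmk}

\section{Adams filtration computations}

\subsection{Recollections from \cite{BK}}

We work in the $\infty$-category of pointed $p$-profinite spaces \cite[\S3]{DAG}, and write $\Map$ for the pointed mapping space. For a pro-$p$ group $G$, the object $BG$ is the pro-system $\{B(G/U)\}$. Until Section \ref{sec:flat}, simply connected spaces of finite type are implicitly $p$-completed. Cohomology is continuous, and has coefficients in $\F_p$ unless others are given.

By a \emph{GEM} we mean a pointed space equivalent to $\prod_{m\geq1}K(W_m,m)$, where the $W_m$ are finite-dimensional $\F_p$-vector spaces. Maps of GEMs are arbitrary pointed maps. A \emph{resolution} of $Z$ is a cosimplicial GEM $K^\bullet$ together with an equivalence $Z\simeq\Tot K^\bullet$. We index its $E_2$-term by filtration $s$ and stem $n$:
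\[
E^{s,n}(K^\bullet)=\pi^s\pi_{s+n}K^\bullet .
\]

\begin{exm}\label{exm:res}
We use three kinds of resolutions.
\begin{enumerate}
\item A simply connected space $Z$ of finite type has the Bousfield--Kan resolution $\F_p^{\bullet+1}Z$. We write $E^{s,n}(Z)$ for its $E_2$-term.
\item If $T$ is a simply connected spectrum of finite type, then $\Omega^\infty(H\F_p^{\wedge\bullet+1}\wedge T)$ is a resolution of $\Omega^\infty T$. Its $E_2$-term is the classical Adams $E_2$-term, which we denote by $E^{s,n}(T)$.
\item Let $j\geq1$. By the stable Dold--Kan correspondence \cite[Theorem 1.2.4.1]{HA}, the tower $\{\Sigma^jH\Z/p^{\min(s+1,j)}\}_{s\geq0}$ is the $\Tot$ tower of a cosimplicial spectrum. Its normalized terms are $\Sigma^{j+s}H\F_p$ for $s<j$, and zero for $s\geq j$. Applying $\Omega^\infty$ gives a resolution of $K(\Z/p^j,j)$ with $E^{s,n}=0$ unless $n=j>s$.
\end{enumerate}
\end{exm}

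The next statement is the connectivity lemma of Bousfield and Kan \cite[IX.5.1, X.6--7]{BK}, applied to the $r$-fold loop space; see also \cite{Bou89}. The finiteness hypothesis rules out $\lim^1$ terms.

\begin{lem}\label{lem:BK}
Let $W^\bullet$ be a cosimplicial pointed space whose terms are $H$-spaces with finite homotopy groups, and let $r\geq0$. If $\pi^s\pi_{s+r}W^\bullet$ is trivial for all $s\geq0$, then $\pi_r\Tot W^\bullet$ is trivial.
\end{lem}

Let $\cU$ be the category of unstable modules over the Steenrod algebra, and put $E^{s,n}_{\cU}(M)=\Ext^s_{\cU}(M,\Sigma^{s+n}\F_p)$. We need a weak form of the vanishing theorems of Adams \cite{Ada} and Bousfield \cite{Bou70a}. We include the short proof, since the intercept will matter.

\begin{lem}\label{lem:line}
If $s>n>0$, then $E^{s,n}(\Sph)=0$, and $E^{s,m+n}_{\cU}(\Sigma^m\F_p)=0$ for every odd $m\geq1$.
\end{lem}

\begin{proof}
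The second group is the homology of the subcomplex $\Lambda(m)$ of the lambda algebra in filtration $s$ and stem $n$. The first is that of $\bigcup_m\Lambda(m)$. We recall the structure of these complexes from \cite{BC,HM}. The generators have filtration $1$. They are $\lambda_k$ in stem $2k(p-1)-1$ for $k\geq1$, and $\mu_k$ in stem $2k(p-1)$ for $k\geq0$. (At $p=2$ they are usually called $\lambda_{2k-1}$ and $\lambda_{2k}$.) The part of $\Lambda(m)$ in stem $0$ is $\Lambda(1)=\F_p[\mu_0]$. For $k\geq1$ there is an exact sequence of complexes
\[
0\to\lambda_k\Lambda(2pk-1)\to\Lambda(2k+1)/\Lambda(2k-1)\to\mu_k\Lambda(2pk+1)\to0,
\]
whose connecting map sends $\mu_k\mu_0^a$ to $\pm\lambda_k\mu_0^{a+1}$.

We induct on $n$. A homology class of filtration $s$ and stem $n$ in an outer term has the form $\lambda_ku$ or $\mu_ku$, where $u$ has filtration $s-1$ and stem at most $n-1$. By induction, $u$ is a scalar multiple of $\mu_0^{s-1}$. Since $s\geq2$, these classes are cancelled by the connecting map. So every quotient $\Lambda(2k+1)/\Lambda(2k-1)$ is acyclic in this bidegree, and hence so is $\Lambda(m)$.
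\end{proof}

\subsection{Computations for Eilenberg--Mac Lane targets}\label{sec:EM}

Fix a uniform group $G$ and put $V=G/G^p$.

\begin{lem}\label{lem:tor}
The group $\Tor_a^{H^*V}(H^*G,\F_p)$ is concentrated in internal degree $2a$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_D$ be a basis of $H^1V=H^1G$, so that $H^*G=\Lambda[x_1,\dots,x_D]$ by Theorem \ref{thm:lazard}. If $p=2$, then $H^*G$ is the quotient of $H^*V=\F_2[x_1,\dots,x_D]$ by the elements $x_i^2$. If $p$ is odd, then $H^*V=\Lambda[x_1,\dots,x_D]\otimes\F_p[y_1,\dots,y_D]$. Each $y_i$ maps to a quadratic expression $q_i(x)$, and $H^*G$ is the quotient by the elements $y_i-q_i(x)$. In both cases we divide by a regular sequence of central elements of degree $2$, and the Koszul resolution gives the claim.
\end{proof}

Consider the cosimplicial pro-$p$ group $[a]\mapsto G\times V^{\times a}$ given by the cobar construction on $G\to V\leftarrow1$. Its cofaces insert the image of $g\in G$, repeat a coordinate in $V$, or append the identity. It is coaugmented by $G^p$. For a GEM $K$, define
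\[
\Phi(K)=\big|\Map(B(G\times V^{\times\bullet}),K)\big|.
\]
The inclusion of the $0$-simplices and the augmentation give a factorization of the restriction map,
\begin{equation}\label{eq:factor}
\Map(BG,K)\to\Phi(K)\to\Map(BG^p,K),
\end{equation}
which is natural for all maps of GEMs. Let $\Psi(K)$ be the fiber of the second map.

\begin{prop}\label{prop:phi}
The space $\Phi(K)$ is connected. For $t\geq1$, the groups $\pi_t\Phi(K)$ and $\pi_t\Psi(K)$ have finite filtrations, natural in $K$, whose subquotients are naturally isomorphic to
\begin{align*}
&H^k(G^p)\otimes\pi_{t+k}K,&&1\leq k\leq t,&&\text{for }\pi_t\Phi(K),\\
&H^k(G^p)\otimes\pi_{t+1+k}K,&&k>t+1,&&\text{for }\pi_t\Psi(K).
\end{align*}
\end{prop}

\begin{proof}
First let $K=K(\F_p,m)$, and let $C_\bullet=\widetilde C^*(G\times V^{\times\bullet};\F_p)[m]$, graded homologically. Then $\Phi(K)$ is the underlying space of $|\tau_{\geq0}C_\bullet|$.

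The map $|C_\bullet|\to\widetilde C^*(G^p;\F_p)[m]$ is an equivalence. Indeed, the $p$-group $V$ acts nilpotently on every $\F_p[V]$-module. So the Eilenberg--Moore theorem \cite{Dwy} applies to $B(G^p/U)\to B(G/U)\to BV$ for each open normal $U\subseteq G^p$, and we pass to the colimit over $U$.

The simplicial vector space $H^*(G\times V^{\times\bullet})$ is the bar construction computing $\Tor^{H^*V}(H^*G,\F_p)$. Hence, in the skeletal spectral sequence of $C_\bullet$, the term $E^2_{a,b}$ is the reduced $\Tor_a$ in internal degree $m-b$. By Lemma \ref{lem:tor}, it is supported on the line $b=m-2a$. The $E^2$-term for $\tau_{\geq0}C_\bullet$ is the part of this with $b\geq0$. A differential $d^r$ lowers $2a+b$ by $r+1$, so both spectral sequences collapse. The point of the line with total degree $a+b=t$ has $b=2t-m$. We conclude that
\[
\pi_t\Phi(K)\to\pi_t\Map(BG^p,K)=\widetilde H^{m-t}(G^p)
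\]
is an isomorphism if $m\leq2t$, and that its source vanishes if $m>2t$.

For a general GEM $K$, choose a product decomposition. Geometric realization of connective complexes commutes with products, since each homotopy group depends only on a finite skeleton. Thus $\Phi(K)$ is connected, and the composite
\[
\pi_t\Phi(K)\to\pi_t\Map(BG^p,K)\to\pi_t\Map(BG^p,\tau_{\leq2t}K)
\]
is an isomorphism. This statement no longer refers to the decomposition.

The Postnikov tower of $K$ is functorial, and it splits for each $K$. It therefore gives a natural filtration of $\pi_t\Map(BG^p,K)$ with subquotients $H^k(G^p)\otimes\pi_{t+k}K$ for $1\leq k\leq D$. We have naturally identified $\pi_t\Phi(K)$ with the quotient given by $k\leq t$. So $\pi_t\Phi(K)\to\pi_t\Map(BG^p,K)$ is injective, and its cokernel is naturally isomorphic to the subgroup given by $k>t$. The statement about $\Psi(K)$ follows from the long exact sequence.
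\end{proof}

If $K^\bullet$ is a resolution of $Z$, totalizing \eqref{eq:factor} factors the restriction map as
\[
\Map(BG,Z)\to\Tot\Phi(K^\bullet)\to\Map(BG^p,Z).
\]

\begin{prop}\label{prop:key}
Let $K^\bullet$ be a resolution of $Z$ and let $r\geq0$.
\begin{enumerate}
\item If $E^{s,n}(K^\bullet)=0$ whenever $n\leq s+2r$, then $\pi_r\Tot\Phi(K^\bullet)$ is trivial.
\item If $r\geq2$ and $E^{s,n}(K^\bullet)=0$ whenever $n>s+2r$, then $\pi_r\Tot\Phi(K^\bullet)\to\pi_r\Map(BG^p,Z)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
The spaces $\Phi(K^s)$ and $\Psi(K^s)$ underlie complexes of $\F_p$-vector spaces with finite homotopy groups, so Lemma \ref{lem:BK} applies to them.

By Proposition \ref{prop:phi}, the cosimplicial group $\pi_{s+r}\Phi(K^\bullet)$ has a finite filtration whose subquotients have $s$-th cohomotopy $H^k(G^p)\otimes E^{s,r+k}(K^\bullet)$, with $k\leq s+r$. These groups vanish in case (1), which proves (1).

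The same description holds for $\pi_{s+r-1}\Psi(K^\bullet)$, now with $k>s+r$. So in case (2) we have $\pi_{r-1}\Tot\Psi(K^\bullet)=0$. Since $\Tot\Psi(K^\bullet)$ is the fiber of $\Tot\Phi(K^\bullet)\to\Map(BG^p,Z)$, this proves (2).
\end{proof}

\begin{cor}\label{cor:null}
If $Z$ has a resolution with $E^{s,n}=0$ for $n\leq s$, then every map $BG\to Z$ is nullhomotopic on $BG^p$.
\end{cor}

\begin{proof}
Restriction factors through $\Tot\Phi(K^\bullet)$, which is connected by Proposition \ref{prop:key}(1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:restrict}(1)]
We may assume $k\geq2$. The class is the Bockstein of an element of $H^{k-1}(G;\Z/p^{k-1})$. That element restricts to zero by Corollary \ref{cor:null} and Example \ref{exm:res}(3).
\end{proof}

\subsection{Computation of $\Sigma^\infty BG^p$}

The splitting amounts to the following lifting statement.

\begin{prop}\label{prop:lift}
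Let $B=\Z$ or $\Z/p^m$, with Moore spectrum $MB$, and let $j\geq1$. Then every map $BG^p\to K(B,j)$ lifts to $\Omega^\infty\Sigma^jMB$.
\end{prop}

\begin{proof}
Let $\overline H$ be the cofiber of $\Sph\to H\Z$. It is simply connected, so $E^{s,n}(\overline H)=0$ for $n\leq1$. The cofiber sequence is short exact on cohomology, and $E^{*,*}(H\Z)$ is concentrated in stem $0$. Hence $E^{s,n}(\overline H)\cong E^{s+1,n-1}(\Sph)$ for $n\geq2$. By Lemma \ref{lem:line}, we get $E^{s,n}(\overline H)=0$ for $n\leq s+1$. As $H^*MB$ is either $\F_p$ or an extension of $\F_p$ by $\Sigma\F_p$, it follows that
\[
E^{s,n}(HB)=0\ \text{ for }n>1,\qquad E^{s,n}(\overline H\wedge MB)=0\ \text{ for }n\leq s+1 .
\]

Put $r=j+1$ and consider the map
\[
Z=\Omega^\infty\Sigma^{2j+1}HB\longrightarrow Z'=\Omega^\infty\Sigma^{2j+1}(\overline H\wedge MB).
\]
It extends to a map $K^\bullet\to K'^\bullet$ of the resolutions in Example \ref{exm:res}(2). We have $E^{s,n}(K^\bullet)=0$ for $n>2r$, and $E^{s,n}(K'^\bullet)=0$ for $n\leq s+2r$.

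The given map is an element of $\pi_r\Map(BG^p,Z)$. By Proposition \ref{prop:key}(2), it comes from $\pi_r\Tot\Phi(K^\bullet)$. Its image in $\pi_r\Map(BG^p,Z')$ therefore comes from $\pi_r\Tot\Phi(K'^\bullet)$, which is zero by Proposition \ref{prop:key}(1). So it lifts to $\pi_r\Map(BG^p,\Omega^\infty\Sigma^{2j+1}MB)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Since $H^*(G^p)$ is finite, the reduced continuous chains of $G^p$ with coefficients in $\Z_p$ form a perfect complex. Write it as a finite sum of complexes $(B_\alpha\otimes\Z_p)[j_\alpha]$, with $B_\alpha=\Z$ or $\Z/p^{m_\alpha}$ and $j_\alpha\geq1$. The projections to the summands define maps $BG^p\to K(B_\alpha,j_\alpha)$. Lifting them by Proposition \ref{prop:lift}, taking adjoints and passing to the limit, we obtain a map
\[
\Sigma^\infty BG^p\to\bigvee_\alpha\Sigma^{j_\alpha}(MB_\alpha)^\wedge_p .
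\]
Smashing with the finite type spectrum $H\F_p$ commutes with limits of towers of connective spectra. So the mod $p$ homology of the source is the reduced continuous homology of $G^p$, and the map is a mod $p$ homology isomorphism by construction. Both sides are $p$-complete and bounded below, so it is an equivalence. Finally, $H_j(G^p;\Z_p)\cong H_j(p\fg;\Z_p)$ by Theorem \ref{thm:lazard} and universal coefficients.
\end{proof}

\subsection{Computations for the target $BU(d)$}

Let $Y=\prod_{i=1}^dK(\Z,2i)$, and let $c\colon BU(d)\to Y$ be given by the Chern classes. We will apply Corollary \ref{cor:null} to the fiber of $c$.

Let $\cV\subset\cU$ be the category of positively graded unstable modules with $P^kx=0$ for $|x|=2k$ (if $p=2$, with $\mathrm{Sq}^kx=0$ for $|x|=k$), and define $E^{s,n}_{\cV}$ as for $\cU$. The indecomposables $QH^*Z$ of a connected space lie in $\cV$. The free object of $\cV$ on a class $\iota_m$ of degree $m$ is $F'(m)=QH^*K(\F_p,m)$.

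Suppose that $Z$ is simply connected of finite type and that $H^*Z$ is a free graded commutative algebra (polynomial if $p=2$). Then there is a natural isomorphism
\begin{equation}\label{eq:Q}
E^{s,n}(Z)\cong E^{s,n}_{\cV}(QH^*Z);
\end{equation}
see \cite{Bou70b} and \cite[\S2]{Mil}. Indeed, $\pi_tK=\Hom_{\cV}(QH^*K,\Sigma^t\F_p)$ for a GEM $K$. Since $H^*Z$ has no higher derived indecomposables, $QH^*(\F_p^{\bullet+1}Z)$ is a free resolution of $QH^*Z$. Both $BU(d)$ and $Y$ satisfy the hypothesis.

\begin{lem}\label{lem:even}
If $i\geq1$ and $s>n>0$, then $E^{s,2i+n}_{\cV}(\Sigma^{2i}\F_p)=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:line}, it suffices to show that these $\Ext$ groups may be computed in the subcategory $\Sigma\cU\subseteq\cV$. For $p=2$ the two categories coincide.

Let $p$ be odd. For a free object $P$ of $\cV$, let $\overline P$ be its largest quotient in $\Sigma\cU$, which is free in $\Sigma\cU$. There is a natural exact sequence of vector spaces
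\[
0\to P^{\mathrm{odd}}\to P\to\overline P\to0,
\]
in which the first map sends an element $x$ of degree $2k+1$ to $\beta P^kx$. To see this, take $P=F'(m)$. Its Cartan basis consists of the admissible monomials of excess less than $m$, together with those of excess $m$ that begin with $\beta$. The former give a basis of $\overline P$. The latter are exactly the elements $\beta P^kx$, with $x$ a basis element of degree $2k+1$.

Now let $P_\bullet$ be a free resolution of $\Sigma^{2i}\F_p$ in $\cV$. Then $P_\bullet^{\mathrm{odd}}$ is acyclic, so $\overline P_\bullet$ is a free resolution of $\Sigma^{2i}\F_p$ in $\Sigma\cU$. The two resolutions have the same maps to $\Sigma^t\F_p$.
\end{proof}

\begin{lem}\label{lem:chern}
The map $E^{s,n}(BU(d))\to E^{s,n}(Y)$ is bijective for $n\leq s+1$.
\end{lem}

\begin{proof}
Let $N$ be the kernel of the surjection $QH^*Y\to QH^*BU(d)$. By \eqref{eq:Q}, there is an exact sequence
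\[
E^{s-1,n+1}_{\cV}(N)\to E^{s,n}(BU(d))\to E^{s,n}(Y)\to E^{s,n}_{\cV}(N).
\]
So it is enough to show that $E^{s,n}_{\cV}(N)=0$ for $n\leq s+3$.

Put $Q_i=QH^*K(\Z,2i)$. Filter $QH^*Y$ by the submodules $\bigoplus_{j\geq i}Q_j$, and filter $QH^*BU(d)$ by degree. On graded pieces we get the surjections $Q_i\to\Sigma^{2i}\F_p$. Thus $N$ is an iterated extension of their kernels $N_i$, and we may treat each $N_i$ separately.

The module $N_i$ is concentrated in degrees at least $2i+2$, so $E^{s,n}_{\cV}(N_i)=0$ for $n\leq2i+1$. The Cartan--Serre basis of $Q_i$ consists of the basis monomials of $F'(2i)$ that do not end in $\beta$. These bases show that
\[
\cdots\to F'(2i+2)\to F'(2i+1)\to F'(2i)\to Q_i\to0,\qquad\iota_{m+1}\mapsto\beta\iota_m,
\]
is exact, so $E^{*,*}_{\cV}(Q_i)$ is concentrated in stem $2i$. For $n\geq2i+2$, we therefore have $E^{s,n}_{\cV}(N_i)\cong E^{s+1,n-1}_{\cV}(\Sigma^{2i}\F_p)$. By Lemma \ref{lem:even}, this vanishes unless $s+1\leq n-1-2i$, and that inequality forces $n\geq s+4$.
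\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:restrict}(2)]
Since $c$ is injective on mod $p$ homology, the map of simplicial vector spaces $\F_pBU(d)\to\F_pY$ has a homotopy retraction. Hence so does each map $\F_p^{s+1}BU(d)\to\F_p^{s+1}Y$. Let $F^s$ be its homotopy fiber. This is a GEM, being the connected fiber of a map of simplicial vector spaces. Thus $F^\bullet$ is a resolution of the fiber $F$ of $c$. The short exact sequences
\[
0\to\pi_{t+1}\F_p^{\bullet+1}BU(d)\to\pi_{t+1}\F_p^{\bullet+1}Y\to\pi_tF^\bullet\to0
\]
give exact sequences
\[
E^{s,n+1}(BU(d))\to E^{s,n+1}(Y)\to E^{s,n}(F^\bullet)\to E^{s+1,n}(BU(d))\to E^{s+1,n}(Y).
\]
By Lemma \ref{lem:chern}, $E^{s,n}(F^\bullet)=0$ for $n\leq s$. A map $BG\to BU(d)$ with zero Chern classes lifts to $F$, so Corollary \ref{cor:null} applies.
\end{proof}

\subsection{Application to flat bundles}\label{sec:flat}

Fix a field isomorphism $\C\cong\C_p$ and a finite extension $L\subset\C_p$ of $\Q_p$. Recall that $\Gamma_n=1+p^nM_d(\cO_L)$, and put $\Gamma=\Gamma_1$. The underlying discrete group $\Gamma^\delta$ is a subgroup of $\GL_d(\C)$, so we have a map $B\Gamma^\delta\to BU(d)$. We write $C(S,R)$ for the ring of continuous functions from a profinite set $S$ to $R$.

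The next lemma combines the \'etale argument of \cite{DS} with Suslin's use of rings of germs of continuous functions \cite{Sus}.

\begin{lem}\label{lem:cts}
The map $B\Gamma^\delta\to BU(d)^\wedge_\ell$ is null for every prime $\ell\neq p$. For $\ell=p$, it factors through a map $\xi\colon B\Gamma\to BU(d)^\wedge_p$ of $p$-profinite spaces.
\end{lem}

\begin{proof}
Consider the maps of simplicial schemes
\[
\coprod_{\Gamma^{\times\bullet}}\Spec\C_p\to\Spec C(\Gamma^{\times\bullet},\C_p)\to B_\bullet\GL_{d,\C_p},
\]
and take the realizations of their $\ell$-profinite \'etale homotopy types. By the comparison theorem \cite{AM}, the composite is the $\ell$-profinite completion of $B\Gamma^\delta\to BU(d)$.

For a profinite set $S$, the space of connected components of $\Spec C(S,\C_p)$ is $S$. The component over a point is the spectrum of the ring of germs of continuous functions at that point. This ring is strictly henselian, because simple roots of polynomials depend continuously on the coefficients. So $\Spec C(S,\C_p)$ has no higher \'etale cohomology with coefficients in $\F_\ell$, and its $\ell$-profinite homotopy type is $S$.

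The middle term is therefore the $\ell$-profinite completion of $\{B(\Gamma/U)\}$. As $\Gamma$ is a pro-$p$ group, this is a point for $\ell\neq p$, and it is $B\Gamma$ for $\ell=p$.
\end{proof}

We now bound the orders of the Chern classes of $\xi$, independently of $d$ and $L$. Let $\cO=\cO_{\C_p}$. We use the following properties of the syntomic complexes $\Z_p(i)$ for $i\geq1$; see \cite[\S\S7--8]{BMS} and \cite[\S\S7--9]{BL}.
\begin{enumerate}
\item[(a)] There are classes $c_i\in H^{2i}(B_\bullet\GL_{d,\Z},\Z_p(i))$ which become the \'etale Chern classes over $\Z[1/p]$.
\item[(b)] On $p$-complete rings, $\Z_p(i)$ commutes with finite products and with $p$-completed filtered colimits.
\item[(c)] The map $\Z_p(i)(\cO)\to R\Gamma_{\text{\'et}}(\C_p,\Z_p(i))=\Z_p\epsilon^i$ is an equivalence. Here $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ generates the Tate module of $\C_p^\times$.
\item[(d)] The composite $\Z_p(i)(\cO)\to\Z_p(i)(\cO/p)\to\Acrys$ sends $\epsilon^i$ to $\pm t^i$, where $t=\log[\epsilon]$.
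\end{enumerate}

\begin{prop}\label{prop:order}
For $i\geq1$, we have $p^{2i-1}c_i(\xi)=0$ in $H^{2i}(\Gamma;\Z_p)$.
\end{prop}

\begin{proof}
Pull back the class in (a) along $\Spec C(\Gamma^{\times\bullet},\cO)\to B_\bullet\GL_d$. By (b), for $R=\cO$ or $\cO/p$ we have
\[
\Z_p(i)(C(S,R))\simeq C(S,\Z_p)\mathbin{\widehat\otimes}\Z_p(i)(R).
\]
By (c) and the construction of $\xi$, the pulled back class is $c_i(\xi)\epsilon^i$, up to a unit. Every element of $\Gamma$ is the identity modulo $p$, so the map $\Spec C(\Gamma^{\times\bullet},\cO/p)\to B_\bullet\GL_d$ factors through the unit section. The class therefore vanishes over $\cO/p$, and (d) gives
\begin{equation}\label{eq:crys}
c_i(\xi)\,t^i=0\quad\text{in }H^{2i}(\Gamma;\Acrys).
\end{equation}

We next estimate the divisibility of $t^i$, following \cite{Fon}. Let $\omega=([\epsilon]-1)/([\epsilon]^{1/p}-1)$. The $k$-th graded piece of the divided power filtration on $\Acrys$ is free over $\cO$ on $\omega^k/k!$, and $t$ has leading term $(\zeta_p-1)\omega$. Write $t^i=p^eu$ with $u\notin p\Acrys$. The graded pieces are torsion-free, so $u$ lies in the $i$-th step of the filtration. Hence $p^e$ divides $(\zeta_p-1)^i\,i!$ in $\cO$, and
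\[
e\leq\frac{i}{p-1}+v_p(i!)\leq\frac{2i-1}{p-1}\leq2i-1 .
\]
Since $\Acrys$ is $p$-complete and torsion-free, there is a $\Z_p$-linear map $\Acrys\to\Z_p$ sending $u$ to $1$. Applying it to \eqref{eq:crys} gives $p^ec_i(\xi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Put $a=1$ for odd $p$ and $a=2$ for $p=2$, so that $\rho$ is trivial modulo $p^{a+2}$. As $\pi_1X$ is finitely generated, we may assume that $A$ is a finitely generated ring.

We first embed $A$ in some $\cO_L$. Let $\mathfrak m$ be a maximal ideal of $A$ containing $p$. Choose a prime $\mathfrak q\subset\mathfrak m$ maximal among those not containing $p$. Then $A_{\mathfrak m}/\mathfrak q$ is a one-dimensional local domain of characteristic zero with finite residue field, so it maps to $\overline\Z_p$. Thus the homomorphisms $A\to\overline\Z_p$ form a nonempty open subset of the $\overline\Q_p$-points of $\Spec(A\otimes\Q)$. This subset contains a smooth point, defined over some finite extension $L$ of $\Q_p$. Choose \'etale coordinates at this point which are defined over $\Q$. A nearby $L$-point with algebraically independent coordinates gives an injection $A\to\cO_L$. Extend it to an isomorphism $\C\cong\C_p$.

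The bundle is now classified by a composite $X\to B\Gamma_{a+2}^\delta\to BU(d)$. For $n\geq a$, the group $\Gamma_n$ is uniform and $(\Gamma_n)^p=\Gamma_{n+1}$ \cite{DDMS}. By Proposition \ref{prop:order} and Proposition \ref{prop:restrict}(1) for $G=\Gamma_a$, the Chern classes of $\xi$ vanish on $\Gamma_{a+1}$. By Proposition \ref{prop:restrict}(2) for $G=\Gamma_{a+1}$, the map $\xi$ is null on $B\Gamma_{a+2}$.

Lemma \ref{lem:cts} now shows that $X\to BU(d)^\wedge_\ell$ is null for every prime $\ell$. Since $X$ is finite and $BU(d)$ is simply connected of finite type, Sullivan's Hasse principle \cite[\S3]{Sul} says that $[X,BU(d)]\to\prod_\ell[X,BU(d)^\wedge_\ell]$ is injective. So the bundle is trivial.
\end{proof}

\end{document}
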